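\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Near-linear Schwartz-Zippel Bounds for Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that certain hypersurfaces in $\C^4$ meet every product of two finite planar sets in a nearly linear number of points. Let $f\in\C[x,y]$ have large degree $d$ and algebraically independent coefficients, and let $P,Q\subset\C^2$ have size $n$. We show that the equation $f(p-q)=0$ has
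\[O_d\big(n^{1+d^{-1/5}}\big)\]
solutions in $P\times Q$. For every dimension $D\geq2$ and every $\eps>0$, we also construct polynomials with integer coefficients for which the corresponding count in $\C^D\times\C^D$ is $O(n^{1+\eps})$. Earlier upper bounds for individual polynomials had the Szemer\'edi-Trotter exponent $4/3$, except for a recent unspecified saving in the case of the real circle.

As corollaries, we find that every norm on $\R^D$ can be approximated by algebraic norms defined over $\Q$ in which $n$ points determine $O(n^{1+\eps})$ unit distances, and that the same bound holds for almost every planar norm given by a form of sufficiently large degree.
\end{abstract}

\section{Introduction}\label{sec:intro}

By the Schwartz-Zippel lemma, a plane curve of degree $d$ contains $O_d(|A|+|B|)$ points of a grid $A\times B\subset\C\times\C$. Mojarrad, Pham, Valculescu, and De Zeeuw \cite{MPVZ} studied the analogous problem for a variety $X\subset\C^2\times\C^2$ and sets $P,Q\subset\C^2$ of size $n$. Assuming that $X$ is not \emph{Cartesian}, i.e., that it contains no product of two curves, they proved a linear bound when $\dim X\leq2$. For hypersurfaces they obtained
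\begin{equation}\label{eq:old}
|X\cap(P\times Q)|=O_{d,\eps}(n^{4/3+\eps}),
\end{equation}
where $4/3$ is the exponent of the Szemer\'edi-Trotter theorem \cite{ST}. Their main open question asks for which hypersurfaces this exponent is tight. They pointed out that it had not been lowered for a single polynomial, and suggested that some polynomials might be more tractable than the one in the unit distance problem of Erd\H os \cite{Er}.

Since then, OpenAI \cite{OA2} has shown that $n$ points in $\R^2$ determine $O(n^\beta)$ unit distances for an unspecified $\beta<4/3$, while the bound $n^{1+o(1)}$ conjectured by Erd\H os has been disproved (see \cite{ABG,Sa}). As far as we know, it remained possible that every hypersurface in $\C^4$ admits $n^{1.33}$ incidences.

In this paper we show that the exponent can be arbitrarily close to $1$. We work with hypersurfaces of the form
\[X_f=\{(p,q)\in\C^D\times\C^D: f(p-q)=0\},\qquad f\in\C[u_1,\ldots,u_D].\]
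In the plane, an exponent close to $1$ turns out to be the typical behavior in large degree. The condition that we need is the following.

\begin{definition}\label{def:slopes}
A polynomial $f\in\C[x,y]$ of degree $d$ has \emph{independent slopes} if, up to a constant factor,
\[f(x,y)=\prod_{i=1}^d(y-\omega_ix)+g(x,y),\qquad \deg g<d,\]
where $\omega_1,\ldots,\omega_d$ are algebraically independent over the field generated by the coefficients of $g$.
\end{definition}

\begin{theorem}\label{thm:curves}
There is a constant $d_0$ with the following property. Let $f\in\C[x,y]$ have degree $d\geq d_0$ and independent slopes, and suppose that the curve $Z(f)$ is nonsingular. Then all finite sets $P,Q\subset\C^2$ satisfy
\[|X_f\cap(P\times Q)|\leq d^2\,(|P|+|Q|)^{1+d^{-1/5}}.\]
\end{theorem}

The hypotheses hold when the coefficients of $f$ are algebraically independent over $\Q$, hence for Lebesgue-almost every real or complex polynomial of degree $d$. They also hold for $f=\varphi-1$, where $\varphi$ is a binary form with algebraically independent coefficients. By the Lindemann-Weierstrass theorem, an explicit example is $\prod_{i=1}^d(y-\exp(\sqrt{p_i})\,x)-1$, with $p_i$ the $i$-th prime.

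Our second main theorem holds in every dimension, and it needs no transcendental coefficients. It concerns the hypersurfaces obtained by smoothing a symmetric polytope. We write $h(\tau)$ for the absolute logarithmic height\footnote{See \cite[Chapter 1]{BG} for heights and the product formula. A fraction $a/b$ in lowest terms has height $\log\max\{|a|,|b|\}$.} of an algebraic number $\tau$.

\begin{theorem}\label{thm:polytopes}
For every $D\geq2$ and $m\geq m_0(D)$, there is a nonzero integer polynomial $\Delta$ in $mD$ variables with the following property. Let $\omega=(\omega_{ij})\in\C^{m\times D}$ satisfy $\Delta(\omega)\neq0$, and let
\[f(u)=\prod_{i=1}^m\Big(1-(\omega_{i1}u_1+\cdots+\omega_{iD}u_D)^2\Big)-\tau .\]
Suppose that either $\omega$ and $\tau$ are algebraic and $h(\tau)$ exceeds a constant $h_0(\omega)\geq0$, or $\tau$ is transcendental over $\Q(\omega)$. Then all finite sets $P,Q\subset\C^D$ satisfy
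\[|X_f\cap(P\times Q)|\leq 2m\,(|P|+|Q|)^{1+m^{-1/(5D)}}.\]
\end{theorem}

In particular, for each $\eps>0$ there is a non-constant $F\in\Z[x,y,s,t]$ for which \eqref{eq:old} can be replaced by $|Z(F)\cap(P\times Q)|=O(n^{1+\eps})$. We do not obtain the full classification asked for in \cite{MPVZ}, and our theorems say nothing about curves of small degree.

Both proofs compare a local and a global statement. A counterexample gives an expander graph whose edges are vectors on $Z(f)$. Measured with any one absolute value, a long edge is close to one of many fixed hyperplanes. The local statement is that the long edges at a typical vertex concentrate on very few of these hyperplanes. The global statement, which comes from the product formula, is that two points of $Z(f)$ can typically share a hyperplane at only a small proportion of the absolute values.

The idea of passing to an expanding subgraph, partitioning it at every scale of every absolute value, and adding up with the product formula is taken from OpenAI's work on distances \cite{OA2} (see also \cite{OA1}). The argument in \cite{OA2} relies on the graph being nearly extremal for the Szemer\'edi-Trotter bound. Our main new tool, Proposition \ref{prop:local}, works at any polynomial density, and we use no incidence theorem. Further antecedents are listed in Section \ref{sec:discussion}.

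\paragraph{Constructions.}
The exponents in our theorems cannot be replaced by $1$. Indeed, $Z(f)$ is infinite, so it contains $k$ vectors whose $n=2^k$ subset sums are distinct. Taking these sums as $P=Q$ gives at least $\frac12n\log_2n$ solutions. Some restriction on $f$ is also needed: the parabola $f=y-x^2$ attains $\Omega(n^{4/3})$, as observed by Valtr \cite{V}. In Theorem \ref{thm:polytopes} some values of $\tau$ must be excluded, since for $\tau=0$ the set $Z(f)$ contains a hyperplane, which allows $n^2$ solutions.

\paragraph{Outline.}
Section \ref{sec:local} establishes the local statement. Theorem \ref{thm:curves} is deduced in Section \ref{sec:curves}, working over a function field, and Theorem \ref{thm:polytopes} in Section \ref{sec:polytopes}, working over a number field. Section \ref{sec:distances} contains the applications to distance problems and their background, and Section \ref{sec:discussion} collects related results and open questions.


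\section{Concentration of directions in expanders}\label{sec:local}

\subsection{Colored expanders}

For a finite graph $G=(V,E)$ and $A\subset V$, we write $\nu(A)=|A|/|V|$. Throughout, $0<\delta\leq1$.

\begin{definition}
A graph $G=(V,E)$ with $E\neq\emptyset$ is a \emph{$\delta$-expander} if every $A\subset V$ spans at most $\nu(A)^{1+\delta}|E|$ edges.
\end{definition}

The next lemma is standard.

\begin{lemma}\label{lem:expander}
(a) A graph with $n$ vertices and more than $kn^{1+\delta}$ edges has a subgraph that is a $\delta$-expander with minimum degree greater than $k$.

(b) In a $\delta$-expander, if $\nu(A)\leq1/2$ and $t$ edges have an endpoint in $A$, then at least $\delta t/2$ edges join $A$ to its complement.
\end{lemma}
\begin{proof}
In a $\delta$-expander, the number $t$ of edges with an endpoint in $A$ satisfies
\begin{equation}\label{eq:touch}
t\geq\big(1-(1-\nu(A))^{1+\delta}\big)|E|\geq\nu(A)|E|.
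\end{equation}
For (a), take an induced subgraph $(V,E)$ that maximizes $|E|/|V|^{1+\delta}$. It is a $\delta$-expander, and by \eqref{eq:touch} each degree is at least $|E|/|V|>k$. For (b), note that $A$ spans at most $2^{-\delta}\nu(A)|E|\leq2^{-\delta}t\leq(1-\delta/2)t$ edges.
\end{proof}

Suppose now that the edges of $G$ are colored and that there are no isolated vertices. For a weight function $\lambda:E\to\R_{\geq0}$ we define
\[S(\lambda)=\sum_{a\in V}\frac1{\deg a}\sum_{\substack{e,e'\ni a\\ \text{of the same color}}}\min\{\lambda(e),\lambda(e')\},\]
where the inner sum is over ordered pairs and includes $e=e'$. This quantity measures how strongly the colors concentrate at the vertices. It is monotone and positively homogeneous in $\lambda$. For a set $E'$ of edges, $S(E')$ denotes its value at the indicator function of $E'$.

We call $E'$ \emph{$R$-orientable} if it can be oriented so that the edges leaving any one vertex have at most $R$ colors. If in such an orientation all tails lie in $A$, then two applications of the Cauchy-Schwarz inequality give
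\begin{equation}\label{eq:cs}
S(E')\geq\sum_{a\in A}\frac{\operatorname{outdeg}(a)^2}{R\deg a}\geq\frac{|E'|^2}{R\sum_{a\in A}\deg a}.
\end{equation}

\begin{lemma}\label{lem:core}
Let $G$ be a $\delta$-expander without isolated vertices, edge-colored with $\chi$ colors. Suppose that $V$ is partitioned into \emph{cells}, and that for each color, $V$ is also partitioned into \emph{slabs} of that color. Let $E_1$ be a set of edges, each of which joins two different cells and lies within a slab of its own color. Let $E_2$ be the set of all other edges that join different cells. Set $M=\chi(8\chi/\delta)^{1/\delta}$, and assume that for some $R\geq1$:
\begin{itemize}
\item[(i)] the edges of $E_1$ from a given vertex to a given cell have at most $R$ colors;
\item[(ii)] for any family of at most $M$ slabs, the edges of $E_1$ that lie in a slab of their own color from this family form an $R$-orientable set.
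\end{itemize}
Then
\[S(E_1)\geq\frac{\delta^2}{32R}|E_1|-|E_2|.\]
\end{lemma}
\begin{proof}
We may assume $|E_2|<\delta|E_1|/8$, since otherwise the right-hand side is not positive.

Suppose first that some cell contains at least half of the vertices. Let $A$ be its complement, and let $t$ be the number of edges with an endpoint in $A$, so $t\geq|E_1|$. By Lemma \ref{lem:expander}(b), at least $\delta t/2$ edges leave $A$. They all belong to $E_1\cup E_2$, so at least $\delta t/4$ of them belong to $E_1$. We orient these away from $A$. By (i) and \eqref{eq:cs},
\[S(E_1)\geq\frac{(\delta t/4)^2}{2Rt}\geq\frac{\delta^2}{32R}|E_1|.\]

Now suppose that every cell has $\nu<1/2$. The cells together span at most $2^{-\delta}|E|$ edges, so $|E_1|+|E_2|\geq\delta|E|/2$, and hence $|E_1|\geq3\delta|E|/8$. Call a slab large if it has $\nu\geq\rho$, where $\rho=(\delta/(8\chi))^{1/\delta}$. There are at most $M$ large slabs. The other slabs of one color together span at most $\rho^\delta|E|=\delta|E|/(8\chi)$ edges. Thus at least $\delta|E|/4$ edges of $E_1$ lie in a large slab of their own color. By (ii) and \eqref{eq:cs} with $A=V$, we get $S(E_1)\geq\delta^2|E|/(32R)$.
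\end{proof}

\subsection{Graphs with generic directions}

Let $D\geq1$ and $m\geq2$, and let $\omega$ be an $m\times D$ matrix over a field $K$ of characteristic zero. Our colors will be the $2m$ pairs $c=(i,\pm)$, and to each we attach the linear form
\[L_c(u)=u_0\pm(\omega_{i1}u_1+\cdots+\omega_{iD}u_D),\qquad u=(u_0,\ldots,u_D)\in K^{D+1}.\]
A \emph{pattern} is a finite loopless multigraph whose edges have these colors, with parallel edges colored differently. It is \emph{realizable} for $\omega$ if we can assign $z_\alpha\in K^{D+1}$ to each vertex $\alpha$ so that
\[L_c(z_\alpha-z_\beta)=0\quad\text{and}\quad z_\alpha\neq z_\beta\qquad\text{for every edge $\alpha\beta$ of color $c$}.\]
Since $K$ is infinite, this says that the solution space of the equations lies in none of the subspaces $z_\alpha=z_\beta$ given by the edges. Realizability is therefore determined by the ranks of finitely many matrices with entries among $0,\pm1,\pm\omega_{ij}$, and it does not depend on the field containing $\omega$.

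The following lemma shows that generic directions are hard to combine in a small point set.

\begin{lemma}\label{lem:orient}
If the $\omega_{ij}$ are algebraically independent over $\Q$, then every realizable pattern with at most $N$ vertices, $N\geq2$, is $R_0$-orientable, where
\[R_0=2(D+1)^2\log_2N\cdot\log_2\big((D+1)N^2\big).\]
\end{lemma}
\begin{proof}
Take a realization over $\Q(\omega)$ and clear denominators, so that the coordinates $z_{\alpha j}$ lie in the polynomial ring $\Q[\omega]$. Fix a monomial ordering. Let $\Lambda$ be the set of leading monomials of the nonzero differences $z_{\alpha j}-z_{\beta j}$, so $|\Lambda|\leq(D+1)N^2$.

For a vertex $\alpha$, an index $j$, and a monomial $\mu$, let $B_\leq(\alpha,j,\mu)$ be the set of vertices $\beta$ for which all monomials of $z_{\alpha j}-z_{\beta j}$ are at most $\mu$. Define $B_<(\alpha,j,\mu)$ in the same way, with strict inequality. Call $\mu$ \emph{light} for $(\alpha,j)$ if $|B_\leq(\alpha,j,\mu)|\geq2|B_<(\alpha,j,\mu)|$. For fixed $(\alpha,j)$ these sets are nested and contain $\alpha$, so at most $\log_2N$ monomials are light. If $\mu$ is the leading monomial of $z_{\alpha j}-z_{\beta j}$, then $B_<(\alpha,j,\mu)$ and $B_<(\beta,j,\mu)$ are disjoint subsets of $B_\leq(\alpha,j,\mu)=B_\leq(\beta,j,\mu)$. In that case $\mu$ is light for $(\alpha,j)$ or for $(\beta,j)$.

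Next, put $\omega_{i0}=1$ and fix a pair $\{j,j'\}$ of distinct indices in $\{0,\ldots,D\}$. Call two monomials \emph{$i$-neighbors} if their ratio is $(\omega_{ij}/\omega_{ij'})^{\pm1}$. These $m$ ratios are multiplicatively independent, so each coset of the group that they generate is a copy of the grid $\Z^m$. A nonempty subset of $\Z^m$ in which every element has neighbors in at least $k$ coordinate directions has at least $2^k$ elements: choose a non-constant coordinate, and apply induction on $k$ to two of its level sets. Hence every nonempty subset of $\Lambda$ has an element with $i$-neighbors in that subset for at most $\log_2|\Lambda|$ values of $i$. Removing such elements one by one, we obtain an enumeration of $\Lambda$, depending on $\{j,j'\}$, in which each monomial has later $i$-neighbors for at most $\log_2|\Lambda|$ values of $i$.

Consider an edge $\alpha\beta$ of color $c=(i,\pm)$. Let $u=z_\alpha-z_\beta$, and let $\mu_j$ be the leading monomial of $u_j$ when $u_j\neq0$. As $u\neq0$ and $L_c(u)=0$, the largest of the monomials $\omega_{ij}\mu_j$ occurs for two indices $j\neq j'$. Then $\mu_j$ and $\mu_{j'}$ are $i$-neighbors; say $\mu_j$ comes first in the enumeration for $\{j,j'\}$. We orient the edge away from an endpoint for which $\mu_j$ is light in coordinate $j$.

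The color of an edge leaving $\alpha$ can now be specified by the ordered pair $(j,j')$, a light monomial for $(\alpha,j)$, one of at most $\log_2|\Lambda|$ values of $i$, and a sign. This leaves at most $R_0$ possibilities.
\end{proof}

\begin{definition}
We say that $\omega$ is \emph{$N$-generic} if any $D+1$ of the forms $L_{(i,\pm)}$ with distinct $i$ are linearly independent, and every pattern with at most $N$ vertices that is realizable for $\omega$ is also realizable for a matrix with algebraically independent entries.
\end{definition}

Only finitely many ranks are involved in this definition, so it holds for all $\omega$ outside the zero set of a nonzero integer polynomial.

\subsection{The local inequality}

From now on we set
\[r=2(D+1),\qquad \chi=2m+1,\qquad N=\lceil M^r\rceil,\qquad R=R_0+r,\qquad \kappa=\frac{\delta^2}{32R},\]
with $M$ as in Lemma \ref{lem:core} and $R_0$ as in Lemma \ref{lem:orient}. Since $\log N=O_D(\delta^{-1}\log(m/\delta))$, we have
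\begin{equation}\label{eq:kappa}
\kappa=\Omega_D\left(\frac{\delta^4}{\log^2(m/\delta)}\right).
\end{equation}

Fix an $N$-generic $\omega$, and let $|\cdot|_v$ be an absolute value on $K$. If it is archimedean, we assume that it is induced by an embedding in $\C$. We write $\|\cdot\|_v$ for the maximum norm, and we put $\log0=-\infty$. The notation $O_v(1)$ stands for a quantity bounded by a constant with two properties. It depends only on $D,m,\delta,\omega$ and the restriction of $|\cdot|_v$ to $\Q(\omega)$. Moreover, it is \emph{zero} whenever $|\cdot|_v$ is non-archimedean and is at most $1$ on a certain finite subset of $\Q(\omega)$, which depends only on $D,m,\delta,\omega$.

Such errors arise from the triangle inequality, and from applying one of finitely many fixed matrices over $\Q(\omega)$. For instance, any set $I$ of $r$ colors includes $D+1$ colors with distinct $i$, so for all $z\in K^{D+1}$ we have
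\begin{equation}\label{eq:span}
\log\|z\|_v\leq\max_{c\in I}\log|L_c(z)|_v+O_v(1).
\end{equation}

\begin{proposition}\label{prop:local}
Let $G$ be a $\delta$-expander without isolated vertices, let $\phi:V\to K^{D+1}$ be any map, and let $s_0\in\R$. For an edge $e=ab$, write $u_e=\pm(\phi(a)-\phi(b))$ and
\[\lambda(e)=\max\{0,\log\|u_e\|_v-s_0\}.\]
Suppose that each edge has one of the $2m$ colors or an extra color $*$, and that $\log|L_c(u_e)|_v\leq s_0$ whenever $e$ has color $c\neq*$. Then
\[S(\lambda)\geq\kappa\sum_{e\in E}\lambda(e)-O_v(1)\,|E|.\]
\end{proposition}

Evenly spread colors would give a factor of about $1/m$ in place of $\kappa$. The point is that $\kappa$ depends only logarithmically on $m$.

\begin{proof}
We omit the subscript $v$ from absolute values. For each $s>s_0$ we partition $K$ as follows. In the non-archimedean case, the parts are the cosets of $\{z:\log|z|\leq s\}$, and we put $\theta=0$. In the archimedean case, the parts are the squares of a uniformly random translate of the square grid of side $\exp(s)$ in $\C$, and we put $\theta=1$. Elements $z,z'$ of the same part satisfy $\log|z-z'|\leq s+O_v(1)$. Conversely, if $\log|z-z'|\leq s'\leq s$, then
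\begin{equation}\label{eq:cut}
\Pr[z\text{ and }z'\text{ lie in different parts}]\leq2\theta\exp(s'-s).
\end{equation}

Put two vertices $a,b$ in the same cell if each coordinate of $\phi(a)$ is in the same part as the corresponding coordinate of $\phi(b)$. Put them in the same slab of color $c\neq*$ if $L_c(\phi(a))$ and $L_c(\phi(b))$ are in the same part. The only slab of color $*$ is $V$. Let $E_1(s)$ consist of the edges $e$ that lie within a slab of their own color and satisfy
\begin{equation}\label{eq:long}
\log\|u_e\|>s+C.
\end{equation}
Here $C=O_v(1)$ is nonnegative and at least as large as the $O_v(1)$ terms that are compared with it below, none of which depends on $C$. In particular, each edge of $E_1(s)$ joins different cells. We check the conditions of Lemma \ref{lem:core}.

For (i), suppose that the edges of $E_1(s)$ from $a$ to one cell have $r$ colors other than $*$, and let $ab$ be one of these edges. For each of the $r$ colors $c$ we then have $\log|L_c(\phi(a)-\phi(b))|\leq s+O_v(1)$. By \eqref{eq:span} this contradicts \eqref{eq:long}. So there are at most $r$ colors, including $*$.

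For (ii), let $\mathcal F$ be a family of at most $M$ slabs, and consider the edges described in (ii). Orient those of color $*$ arbitrarily, and discard the slab of color $*$ from $\mathcal F$. If one of the other edges has an endpoint that lies in fewer than $r$ slabs of $\mathcal F$, orient it away from such an endpoint. These vertices get at most $r$ outgoing colors in total.

For each remaining vertex, choose $r$ slabs of $\mathcal F$ that contain it; these have distinct colors. Grouping the vertices according to this choice gives at most $N$ clusters. For each cluster $\alpha$, let $z_\alpha$ be the image under $\phi$ of one of its vertices. By \eqref{eq:span},
\begin{equation}\label{eq:cluster}
\log\|\phi(a)-z_\alpha\|\leq s+O_v(1)\qquad\text{for all }a\in\alpha.
\end{equation}
So, by \eqref{eq:long}, each edge that is not yet oriented joins two different clusters. After identifying parallel edges of the same color, these edges form a pattern on the clusters.

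We claim that this pattern is realizable. Let $A$ be the matrix of its equations $L_c(z_\alpha-z_\beta)=0$. By \eqref{eq:cluster} and the definition of slabs, the vector $z=(z_\alpha)$ satisfies $\log\|Az\|\leq s+O_v(1)$. For each of the finitely many possible matrices $A$, fix in advance a matrix $B$ over $\Q(\omega)$ with $ABA=A$. Then $z'=z-BAz$ satisfies
\[Az'=0\qquad\text{and}\qquad\log\|z'-z\|\leq s+O_v(1).\]
If $z'_\alpha=z'_\beta$ for an edge $\alpha\beta$ of the pattern, then \eqref{eq:cluster} would contradict \eqref{eq:long}. This proves the claim. Since $\omega$ is $N$-generic, Lemma \ref{lem:orient} shows that the pattern is $R_0$-orientable. Pulling back its orientation establishes (ii).

Let $E_2(s)$ be as in Lemma \ref{lem:core}. Two edges $e,e'$ can both lie in $E_1(s)$ only if $s-s_0<\min\{\lambda(e),\lambda(e')\}$. Therefore
\[S(\lambda)\geq\int_{s_0}^\infty\mathbb E\,S(E_1(s))\,ds\geq\sum_{e\in E}\int_{s_0}^\infty\big(\kappa\Pr[e\in E_1(s)]-\Pr[e\in E_2(s)]\big)\,ds.\]
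Fix $e$, and write $T=\log\|u_e\|$. For $s_0<s<T-C$, the hypothesis and \eqref{eq:cut} show that $e\in E_1(s)$ except with probability at most $2\theta\exp(s_0-s)$. For $s\geq T$, the edge joins different cells with probability at most $2\theta(D+1)\exp(T-s)$. The remaining values of $s$ have measure at most $C$. Thus
\[\int_{s_0}^\infty\Pr[e\in E_1(s)]\,ds\geq\lambda(e)-C-2\theta,\qquad \int_{s_0}^\infty\Pr[e\in E_2(s)]\,ds\leq C+2\theta(D+2).\]
As $C$ and $\theta$ are $O_v(1)$, the proposition follows.
\end{proof}


\section{Curves in the plane}\label{sec:curves}

Let $f=\prod_{i=1}^d(y-\omega_ix)+g$ be as in Theorem \ref{thm:curves}. Its $d$ points at infinity are distinct, so the projective closure of $Z(f)$ is nonsingular, and in particular $f$ is irreducible.

We treat one slope $\tau=\omega_d$ as a variable. Let $k\subset\C$ be the algebraic closure of the field generated by $\omega_1,\ldots,\omega_{d-1}$ and the coefficients of $g$. Let $K$ be a finite extension of $k(\tau)$, viewed as the function field of a smooth projective curve over $k$. Each point $v$ of that curve gives an absolute value $|z|_v=\exp(-\operatorname{ord}_vz)$, which is trivial on $k$, and we have the product formula $\sum_v\log|z|_v=0$ for $z\neq0$.

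For $u=(x,y)\in K^2$, define
\[T_v(u)=\log\max\{1,|x|_v,|y|_v\},\qquad h(u)=\sum_vT_v(u).\]
When $T_v(u)>0$, we call the value of $y/x$ at $v$ the \emph{direction} of $u$ at $v$. It lies in $k\cup\{\infty\}$, as does the value $\tau(v)$. Put $\alpha_v=1$ if $|\tau|_v\leq1$ and $\alpha_v=1/\tau$ otherwise, so that the coefficients of $\alpha_vf$ are integral at $v$.

\begin{lemma}\label{lem:directions}
If $f(u)=0$ and $T_v(u)>0$, then the direction of $u$ at $v$ is one of $\omega_1,\ldots,\omega_{d-1},\tau(v)$. If it is $\omega_i$ with $i<d$ and $\omega_i\neq\tau(v)$, then $|y-\omega_ix|_v\leq1$.
\end{lemma}
\begin{proof}
We have
\[|\alpha_v(y-\tau x)|_v\prod_{i<d}|y-\omega_ix|_v=|\alpha_vg(u)|_v\leq\|u\|_v^{d-1}.\]
The first factor on the left equals $\|u\|_v$ unless the direction is $\tau(v)$, and the factor indexed by $i$ equals $\|u\|_v$ unless the direction is $\omega_i$. Both claims follow.
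\end{proof}

For $u,u'\in K^2$, let $\gamma(u,u')$ be the sum of $\min\{T_v(u),T_v(u')\}$ over those $v$ at which $u$ and $u'$ have the same direction. In particular $\gamma(u,u)=h(u)$. The next lemma shows that for distinct points of the curve, $\gamma$ is on average smaller by a factor of order $d$. We prove it with the determinant method of Bombieri and Pila \cite{BP}, in a local form like that of Heath-Brown \cite{HB}.

\begin{lemma}\label{lem:det}
If $u_1,\ldots,u_{d^2}\in K^2$ are distinct zeros of $f$, then
\[\sum_{a,b}\gamma(u_a,u_b)\leq(8d+2)\sum_ah(u_a).\]
\end{lemma}
\begin{proof}
The canonical divisor of the projective curve has degree $d^2-3d$, and the line bundle $\mathcal O(2d)(-u_1-\cdots-u_{d^2})$ has degree $d^2$. By Riemann-Roch, the points impose independent conditions on the sections of $\mathcal O(2d)$, all of which come from polynomials of degree at most $2d$. We can thus choose $d^2$ monomials of degree at most $2d$ whose values at the points form a matrix with nonzero determinant $\Theta$. Row $a$ corresponds to $u_a=(x_a,y_a)$.

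Fix $v$, write $T_a=T_v(u_a)$, and let $\mathcal O_v$ be the completed valuation ring. The rows with $T_a=0$ have entries in $\mathcal O_v$. For the points with a given direction $\xi$, we use the coordinates
\[(z,w)=(1/x,\ y/x-\xi)\quad\text{if }\xi\neq\infty,\qquad (z,w)=(1/y,\ x/y)\quad\text{if }\xi=\infty.\]
Then $\log|z_a|_v=-T_a$ and $|w_a|_v<1$. The expression $\psi=\alpha_vz^df$ is a polynomial in $z,w$ over $\mathcal O_v$. The reduction of $\psi(0,w)$ at $v$ is a product of $d$ nonzero polynomials of degree at most one, of which one or two vanish at $w=0$. By Weierstrass division \cite[Chapter IV, \S9]{La}, each element of $\mathcal O_v[[z,w]]$ is congruent modulo $\psi$ to one of the form $A(z)+wB(z)$. Any of our monomials becomes a polynomial in $z,w$ over $k$ when multiplied by $z^{2d}$. Hence $z_a^{2d}$ times row $a$ equals
\[\sum_{i\geq0}z_a^i(A_i+w_aB_i),\]
where the row vectors $A_i,B_i$ have entries in $\mathcal O_v$ and depend on $\xi$, but not on $a$.

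Expand the determinant of the rescaled matrix by multilinearity. A nonzero term uses each of these vectors at most once, so among the rows with direction $\xi$, each exponent $i_a$ occurs at most twice. For $s>0$, let $j_\xi(s)$ be the number of rows with direction $\xi$ and $T_a>s$. The exponents of these rows add up to at least $0+0+1+1+\cdots\geq j_\xi(s)(j_\xi(s)-2)/4$. Therefore
\[\sum_ai_aT_a\geq\sum_\xi\int_0^\infty\frac{j_\xi(s)^2-2j_\xi(s)}4\,ds=\frac14\sum_{a\sim b}\min\{T_a,T_b\}-\frac12\sum_aT_a,\]
where $a\sim b$ means that $u_a$ and $u_b$ have the same direction at $v$. Undoing the rescaling, we find
\[\log|\Theta|_v\leq\Big(2d+\frac12\Big)\sum_aT_a-\frac14\sum_{a\sim b}\min\{T_a,T_b\}.\]
Summing over $v$ and using the product formula finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $\delta=d^{-1/5}$, and suppose that $P,Q$ violate the bound. Form the bipartite graph on the disjoint union of $P$ and $Q$ whose edges are the pairs with $f(p-q)=0$. By Hilbert's Nullstellensatz, the equations given by the edges, together with the conditions that the points within $P$ and within $Q$ are distinct, have a solution over the algebraic closure of $k(\tau)$. So we may assume that $P,Q\subset K^2$ for a field $K$ as above. By Lemma \ref{lem:expander}(a), we can pass to a $\delta$-expander $G=(V,E)$ with minimum degree greater than $d^2$.

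For an edge $e=pq$ put $u_e=p-q$. Edges that share a vertex give distinct zeros of $f$. Let
\[H=\sum_{e\in E}h(u_e),\qquad H_a=\sum_{e\ni a}h(u_e).\]
We first show that $H>0$. Write $f=(y\Psi+g)-\tau x\Psi$, where $\Psi=\prod_{i<d}(y-\omega_ix)$. A zero $u$ of $f$ with $h(u)=0$ lies in $k^2$, so it is a common zero of $y\Psi+g$ and $x\Psi$. These polynomials are coprime, because $f$ has no linear factor. By B\'ezout's inequality there are at most $d^2$ such points, which is less than the degree of any vertex.

For each $v$ we apply Proposition \ref{prop:local} with $D=1$, $m=d-1$, and $s_0=0$, where $\phi$ sends a point $(x,y)$ to $(y,x)$. An edge gets color $(i,-)$ if $u_e$ has direction $\omega_i\neq\tau(v)$ at $v$, and color $*$ in all other cases. Lemma \ref{lem:directions} verifies the hypothesis. It also shows that two edges of positive weight have the same color exactly when they have the same direction. The error $O_v(1)$ vanishes, since $|\cdot|_v$ is trivial on $k$. Summing over $v$ gives
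\begin{equation}\label{eq:lowercurves}
\kappa H\leq\sum_{a\in V}\frac1{\deg a}\sum_{e,e'\ni a}\gamma(u_e,u_{e'}).
\end{equation}

On the other hand, averaging Lemma \ref{lem:det} over all sets of $d^2$ edges at $a$ yields
\[\frac1{\deg a}\sum_{\substack{e,e'\ni a\\ e\neq e'}}\gamma(u_e,u_{e'})\leq\frac{8d+2}{d^2-1}H_a\leq\frac9dH_a\]
for $d\geq5$. The terms with $e=e'$ add $H_a/\deg a\leq H_a/d$. Since $\sum_aH_a=2H>0$, it follows from \eqref{eq:lowercurves} that $\kappa\leq20/d$. But \eqref{eq:kappa} gives $\kappa=\Omega(d^{-4/5}/\log^2d)$, a contradiction for large $d$.
\end{proof}


\section{Hypersurfaces in any dimension}\label{sec:polytopes}

In the notation of Section \ref{sec:local}, the equation $f(p-q)=0$ of Theorem \ref{thm:polytopes} reads
\begin{equation}\label{eq:product}
\prod_cL_c(u)=\tau,\qquad u=(1,p-q).
\end{equation}
In place of the determinant $\Theta$, we use a polynomial of degree $o(m)$ that vanishes whenever two vectors lie in the same hyperplane $Z(L_c)$. Set
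\[t=\lceil Dm^{1/D}\rceil,\qquad b=2t^{D-1}=O_D(m^{1-1/D}).\]
Since $\binom{t-1+D}{D}\geq t^D/D!\geq m$, a general set of $m$ points in $\mathbb P^D$ imposes independent conditions on forms of degree $t-1$.

\begin{lemma}\label{lem:resultant}
Suppose that the $m$ points $(1:\omega_{i1}:\cdots:\omega_{iD})$ impose independent conditions on forms of degree $t-1$. Then there is a finite set of polynomials $\Phi(u,u')$ over $\Q(\omega)$, homogeneous of degree $b$ in each of $u$ and $u'$, such that:
\begin{itemize}
\item[(i)] each $\Phi$ lies in the ideal $(L_c(u),L_c(u'))$ for every color $c$;
\item[(ii)] if $K\supset\Q(\omega)$ is a field, $u,u'\in K^{D+1}$ are linearly independent, and $L_c(u)\neq0$ for all $c$, then some $\Phi$ is nonzero at $(u,u')$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a basis of the space of polynomials of this bidegree that satisfy (i). It suffices to find, for each pair as in (ii), an element of that space which does not vanish at it.

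Let $Y\subset\mathbb P^D$ be the set of the $m$ points. The forms of degree $t$ that vanish on $Y$ have no other common zero over $\overline K$. Indeed, given $\xi\notin Y$, take a linear form $\ell$ that vanishes at $\xi$ and nowhere on $Y$, and a form $J$ of degree $t$ with $J(\xi)\neq0$. There is a form $J'$ of degree $t-1$ with $\ell J'=J$ on $Y$, and then $J-\ell J'$ vanishes on $Y$ but not at $\xi$.

The linear space $\{\xi\in\mathbb P^D:u\cdot\xi=u'\cdot\xi=0\}$ has dimension $D-2$ and is disjoint from $Y$. The space of forms of degree $t$ vanishing on $Y$ is defined over the infinite field $\Q(\omega)$. So we can successively choose $J_1,\ldots,J_{D-1}$ from it, with coefficients in $\Q(\omega)$, each lowering the dimension of the common zero set in this linear space, until that set is empty. Consider the resultant (see \cite[Chapter 3]{CLO})
\[\Phi^+(u,u')=\operatorname{Res}_\xi(u\cdot\xi,\ u'\cdot\xi,\ J_1,\ldots,J_{D-1}),\]
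with $u,u'$ now regarded as variables. It is homogeneous of degree $t^{D-1}$ in each of $u,u'$, and it vanishes exactly when the $D+1$ forms have a common zero in $\mathbb P^D$. Thus it is nonzero at the given pair. For $c=(i,+)$ it vanishes on the linear space $L_c(u)=L_c(u')=0$, so it lies in the corresponding ideal. Replacing $\omega$ by $-\omega$ gives a polynomial $\Phi^-$ for the colors $(i,-)$, and $\Phi^+\Phi^-$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polytopes}]
Let $\delta=m^{-1/(5D)}$ and $d=2m$. By \eqref{eq:kappa} we have $\kappa m=\Omega_D(m^{1-4/(5D)}/\log^2m)$, so we can choose $m_0(D)$ such that
\begin{equation}\label{eq:choice}
d\geq r\qquad\text{and}\qquad\kappa m\geq4rb+3.
\end{equation}
Choose $\Delta$ so that $\Delta(\omega)\neq0$ implies that $\omega$ is $N$-generic and satisfies the hypothesis of Lemma \ref{lem:resultant}.

We first assume that $\omega$ and $\tau\neq0$ are algebraic and that $P,Q$ violate the bound, and we show that $h(\tau)=O_\omega(1)$. As in the previous section, we may assume that $\omega$, $\tau$, and all coordinates lie in a number field $K$, and we may pass to a $\delta$-expander $G=(V,E)$ with minimum degree greater than $d$. Set $\phi(p)=(1,p)$ for $p\in P$ and $\phi(q)=(0,q)$ for $q\in Q$. For each edge $e=pq$, the vector $u_e=(1,p-q)$ satisfies \eqref{eq:product}.

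Normalize the absolute values of $K$ to extend the standard ones on $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. The product formula states that $\sum_vn_v\log|z|_v=0$ for $z\neq0$. The weights of the places above a given place of $\Q(\omega)$ add up to the weight of that place. Consequently $\sum_vn_vO_v(1)=O_\omega(1)$, with a constant that is independent of $K$, $\tau$, and $G$. Define
\[T_v(e)=\log\|u_e\|_v\geq0,\qquad h(e)=\sum_vn_vT_v(e),\qquad H=\sum_{e\in E}h(e).\]

\emph{The coloring.} Fix $v$. For an edge $e$, consider the $d$ numbers $T_v(e)-\log|L_c(u_e)|_v$. Let $A_v(e)$ be the largest, and give $e$ a color $c$ that attains it. Each of the numbers is at least $-O_v(1)$, and by \eqref{eq:span} all but the $r$ largest are at most $O_v(1)$. Adding them up and using \eqref{eq:product}, we get
\begin{equation}\label{eq:sum}
-O_v(1)\leq dT_v(e)-\log|\tau|_v\leq rA_v(e)+O_v(1).
\end{equation}
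With $\log^+=\max\{0,\log\}$, put
\[\sigma=\tfrac1d\log^+|\tau|_v,\quad\eta=\log^+|1/\tau|_v,\quad\lambda(e)=\max\{0,T_v(e)-\sigma\},\quad W_v(e)=d\lambda(e)+\eta.\]
We have $\lambda(e)=T_v(e)-\sigma+O_v(1)$; this is clear if $\sigma=0$, and follows from \eqref{eq:sum} if $\sigma>0$. Hence
\begin{equation}\label{eq:W}
W_v(e)=dT_v(e)-\log|\tau|_v+O_v(1)\leq rA_v(e)+O_v(1).
\end{equation}
Summing over $v$, and using $W_v(e)\geq\eta$ and $h(1/\tau)=h(\tau)$, we obtain
\begin{equation}\label{eq:total}
h(\tau)\leq\sum_vn_vW_v(e)=d\,h(e)+O_\omega(1).
\end{equation}

\emph{The lower bound.} If $e$ has color $c$ at $v$, then \eqref{eq:W} and $d\geq r$ give
\[\log|L_c(u_e)|_v=T_v(e)-A_v(e)\leq\sigma+\lambda(e)-\frac{d\lambda(e)+\eta}r+O_v(1)\leq\sigma-\frac\eta r+O_v(1).\]
So Proposition \ref{prop:local} applies with $s_0=\sigma+C$ and with $s_0=\sigma-\eta/r+C$, for a suitable nonnegative $C=O_v(1)$. Note that $\max\{0,T_v(e)-\sigma+\eta/r\}=\lambda(e)+\eta/r$, since $\sigma=0$ when $\eta>0$. The two resulting weight functions are therefore at most $\lambda$ and $\lambda+\eta/r$ respectively, and differ from these by at most $C$. Write $S_v$ for the quantity $S$ defined by the coloring at $v$. Since $W_v\geq d\lambda$ and $W_v\geq r(\lambda+\eta/r)$, we get
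\[S_v(W_v)\geq\frac d2S_v(\lambda)+\frac r2S_v(\lambda+\eta/r)\geq\frac\kappa2\sum_{e\in E}W_v(e)-O_v(1)|E|.\]
Together with \eqref{eq:total}, this gives
\begin{equation}\label{eq:lower}
\sum_vn_vS_v(W_v)\geq\kappa mH-O_\omega(|E|).
\end{equation}

\emph{The upper bound.} Let $e\neq e'$ share a vertex. The vectors $u_e,u_{e'}$ are distinct and have first coordinate $1$, so they are linearly independent. As $\tau\neq0$, Lemma \ref{lem:resultant}(ii) provides $\Phi$ with $\Phi(u_e,u_{e'})\neq0$. At every place,
\[\log|\Phi(u_e,u_{e'})|_v\leq b\big(T_v(e)+T_v(e')\big)+O_v(1).\]
If $e$ and $e'$ have the same color $c$ at $v$, we write $\Phi=L_c(u)\Phi_1+L_c(u')\Phi_2$ with fixed bihomogeneous $\Phi_1,\Phi_2$ over $\Q(\omega)$. This shows that at such a place we may subtract $\min\{A_v(e),A_v(e')\}$ from the right-hand side. By the product formula and \eqref{eq:W},
\[\sum_{\substack{v:\ e,e'\text{ have the}\\ \text{same color at }v}}n_v\min\{W_v(e),W_v(e')\}\leq rb\big(h(e)+h(e')\big)+O_\omega(1).\]
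For the terms with $e=e'$ we use \eqref{eq:total} and $\deg a>d$. Altogether,
\[\sum_vn_vS_v(W_v)\leq\sum_{a\in V}\sum_{e\ni a}\big((2rb+1)h(e)+O_\omega(1)\big)=(4rb+2)H+O_\omega(|E|).\]
Comparing with \eqref{eq:lower} and \eqref{eq:choice}, we conclude that $H=O_\omega(|E|)$. Thus some edge has $h(e)=O_\omega(1)$, and \eqref{eq:total} gives $h(\tau)\leq h_0(\omega)$ for a constant $h_0(\omega)$. This settles the algebraic case.

\emph{Transcendental $\tau$.} Suppose that $\tau$ is transcendental over $\Q(\omega)$ and that $P,Q$ violate the bound. Let $\mathcal A\subset\C$ be the algebra generated over $\overline\Q[\omega][\tau]$ by the coordinates of the points and the inverses of all nonzero differences of coordinates. By \cite[Proposition 5.23]{AM}, there is a nonzero $\pi\in\overline\Q[\omega][\tau]$ such that every homomorphism $\overline\Q[\omega][\tau]\to\overline\Q$ not vanishing on $\pi$ extends to $\mathcal A$. Specialize $\omega$ to an algebraic $\omega'$ at which neither $\Delta$ nor the leading coefficient of $\pi$ vanishes. Then send $\tau$ to an integer of height greater than $h_0(\omega')$ that is not a root of the specialized $\pi$. The extension to $\mathcal A$ keeps distinct points distinct and preserves the equations, which contradicts the algebraic case.
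\end{proof}


\section{Repeated and distinct distances in algebraic norms}\label{sec:distances}

\subsection{Repeated distances}

The bound $O(n^{4/3})$ of Spencer, Szemer\'edi, and Trotter \cite{SST} for unit distances extends to all strictly convex norms on $\R^2$, and Valtr \cite{V} found a semialgebraic norm that attains it. The Euclidean norm allows more than $n^{1.014}$ unit distances in the plane for infinitely many $n$ \cite{Sa}, and $\Omega(n^2)$ in dimension at least four. In the other direction, Matou\v sek \cite{Ma} proved that most planar norms, in the sense of Baire category, allow only $O(n\log n\log\log n)$. Alon, Buci\'c, and Sauermann \cite{ABS} obtained $\frac D2n\log_2n$ for most norms on $\R^D$, which is asymptotically sharp \cite{GST}.

A category theorem gives no information about a prescribed finite-dimensional family of norms, or about the countably many norms defined over $\Q$. Our theorems apply to such families. We call a norm \emph{algebraic over $\Q$} if its unit sphere is a connected component of the real zero set of a polynomial with integer coefficients.

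\begin{corollary}\label{cor:norms}
Let $D\geq2$ and $\eps>0$. Every norm on $\R^D$ is a limit of smooth, strictly convex norms that are algebraic over $\Q$, in each of which any $n$ points determine $O(n^{1+\eps})$ unit distances.
\end{corollary}
\begin{proof}
Approximate the unit ball by a polytope $\Pi=\{u:|\ell_i(u)|\leq1\text{ for }i=1,\ldots,m\}$, where the $\ell_i$ are linear forms. By repeating forms we may assume that $m\geq m_0(D)$ and $m^{-1/(5D)}\leq\eps$. After a small perturbation, the coefficient matrix $\omega$ of the forms is rational and satisfies $\Delta(\omega)\neq0$.

On the interior of $\Pi$, the even function $\psi=\sum_i\log(1-\ell_i^2)$ has negative definite Hessian, takes its maximum $0$ at the origin, and tends to $-\infty$ at the boundary. So for $0<\tau<1$ the set $\{\psi\geq\log\tau\}$ is the unit ball of a smooth, strictly convex norm, and it tends to $\Pi$ as $\tau\to0$. Its boundary is a component of the real zero set of $\prod_i(1-\ell_i^2)-\tau$. Now apply Theorem \ref{thm:polytopes} with $\tau=1/j$ for a large integer $j$.
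\end{proof}

The simplest algebraic norms on the plane are those of the form $\varphi(x,y)^{1/d}$, for a real binary form $\varphi$ of even degree $d$. The forms that define norms include a neighborhood of $(x^2+y^2)^{d/2}$, and the next statement covers almost all of them.

\begin{corollary}\label{cor:forms}
Let $\varphi$ be a binary form of degree $d\geq d_0$ whose coefficients are algebraically independent over $\Q$. For every finite $P\subset\C^2$ and every $a\in\C\backslash\{0\}$,
\[|\{(p,q)\in P\times P:\varphi(p-q)=a\}|=O_d\big(|P|^{1+d^{-1/5}}\big).\]
\end{corollary}
\begin{proof}
Scale $P$ so that $a=1$, and apply Theorem \ref{thm:curves} to $\varphi-1$.
\end{proof}

The value $a=0$ is a true exception, because $Z(\varphi)$ is a union of lines.

\subsection{Distinct distances}

Guth and Katz \cite{GK} showed that $n$ points in the Euclidean plane determine $\Omega(n/\log n)$ distinct distances, while a grid in $\R^D$ determines only $O(n^{2/D})$. For general polynomials, \cite{MPVZ} gives the exponent $2/3$; see \cite{MS} for recent bounds for semialgebraic norms. Since the bounds above apply to every nonzero distance, the pigeonhole principle gives the following.

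\begin{corollary}
Any $n\geq2$ points in $\R^D$ determine $\Omega(n^{1-\eps})$ distinct distances in each of the algebraic norms of Corollary \ref{cor:norms}. For even $d\geq d_0$ and almost every real form $\varphi$ of degree $d$ that defines a norm, any $n\geq2$ points in $\R^2$ determine $\Omega_d(n^{1-d^{-1/5}})$ distinct distances in that norm.
\end{corollary}


\section{Discussion}\label{sec:discussion}

\paragraph{Tightness.}
Our exponents tend to $1$ as the degree grows, but for a fixed polynomial a gap remains between our upper bound and the lower bound $\Omega(n\log n)$.

\begin{question}
Is there a single non-constant $f\in\C[x,y]$ such that $|X_f\cap(P\times Q)|\leq n^{1+o(1)}$ for all sets $P,Q\subset\C^2$ of size $n$?
\end{question}

Our argument cannot answer this, because $\kappa$ tends to zero with $\delta$, while the gain in Lemma \ref{lem:det} is only a factor of order $d$.

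\paragraph{About the constants.}
The proof of Theorem \ref{thm:curves} allows $\delta=O(d^{-1/4}\log^{1/2}d)$, and we have not tried to optimize this or to compute $d_0$. The polynomial $\Delta$ and the threshold $h_0(\omega)$ are determined by finite linear algebra, but they involve all patterns with $N$ vertices, so the integer polynomials produced by the proof have enormous coefficients.

\paragraph{Related results.}
Besides \cite{OA1,OA2}, several parts of the argument have precedents. Polytopes with generically placed facets are used in \cite{Ma} and \cite{ABS}, in combination with graph expansion in the former and with isoperimetry in $\Z^m$ in the latter. Lemma \ref{lem:orient} is a relative of the results of Konyagin and \L aba \cite{KL} and Conlon and Lim \cite{CL} on transcendental dilates, and its light monomials come from the heavy-light decomposition of Sleator and Tarjan \cite{SlT}. Lemma \ref{lem:det} is a gap principle in the spirit of Mumford \cite{Mu}. The upper bound in Section \ref{sec:polytopes} is an elementary counterpart of the greatest common divisor estimates of Corvaja and Zannier \cite{CZ}.

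\paragraph{Possible extensions.}
We do not know whether genericity is needed in Theorem \ref{thm:curves}. The curve $y=x^d$ and a grid of size $k\times k^d$ show that, for arbitrary irreducible curves, the exponent cannot be smaller than $1+1/(d+1)$.

\begin{question}
Are there numbers $\delta_d\to0$ such that $|X_f\cap(P\times Q)|=O_f(n^{1+\delta_d})$ for every irreducible $f\in\C[x,y]$ of degree $d$?
\end{question}

Theorem \ref{thm:polytopes} also bounds many hypersurfaces that are not translation invariant, namely those defined by $f(\iota(p)-\iota'(q))=0$ for injective polynomial maps $\iota,\iota':\C^2\to\C^D$. It does not reach a general polynomial $F(x,y,s,t)$ of large degree, since our proofs use that the leading form splits into linear factors. We expect that the exponent tends to $1$ in that case as well.

\begin{thebibliography}{99}

\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang, and M. M. Wood, \emph{Remarks on the disproof of the unit distance conjecture}, arXiv:2605.20695.

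\bibitem{ABS} N. Alon, M. Buci\'c, and L. Sauermann, \emph{Unit and distinct distances in typical norms}, Geom. Funct. Anal. \textbf{35} (2025), 1--42.

\bibitem{AM} M. F. Atiyah and I. G. Macdonald, \emph{Introduction to Commutative Algebra}, Addison-Wesley, 1969.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{CL} D. Conlon and J. Lim, \emph{Sums of transcendental dilates}, arXiv:2212.10128.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{A lower bound for the height of a rational function at $S$-unit points}, Monatsh. Math. \textbf{144} (2005), 203--224.

\bibitem{CLO} D. Cox, J. Little, and D. O'Shea, \emph{Using Algebraic Geometry}, 2nd ed., Springer, 2005.

\bibitem{Er} P. Erd\H os, \emph{On sets of distances of $n$ points}, Amer. Math. Monthly \textbf{53} (1946), 248--250.

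\bibitem{GST} J. Greilhuber, C. Schildkraut, and J. Tidor, \emph{More unit distances in arbitrary norms}, arXiv:2410.07557.

\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H os distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015), 155--190.

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--598.

\bibitem{KL} S. Konyagin and I. \L aba, \emph{Distance sets of well-distributed planar sets for polygonal norms}, arXiv:math/0405017.

\bibitem{La} S. Lang, \emph{Algebra}, revised 3rd ed., Springer, 2002.

\bibitem{MS} L. MacArthur and A. Sheffer, \emph{Distinct distances under well-behaved norms}, arXiv:2611.29686.

\bibitem{Ma} J. Matou\v sek, \emph{The number of unit distances is almost linear for most norms}, Adv. Math. \textbf{226} (2011), 2618--2628.

\bibitem{MPVZ} H. N. Mojarrad, T. Pham, C. Valculescu, and F. de Zeeuw, \emph{Schwartz-Zippel bounds for two-dimensional products}, Discrete Analysis 2017:20.

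\bibitem{Mu} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem{OA1} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, \emph{A power saving for planar unit distances}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sa} W. Sawin, \emph{An explicit lower bound for the unit distance problem}, arXiv:2605.20579.

\bibitem{SlT} D. D. Sleator and R. E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. \textbf{26} (1983), 362--391.

\bibitem{SST} J. Spencer, E. Szemer\'edi, and W. T. Trotter, \emph{Unit distances in the Euclidean plane}, in: Graph Theory and Combinatorics, Academic Press, 1984, 293--303.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica \textbf{3} (1983), 381--392.

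\bibitem{V} P. Valtr, \emph{Strictly convex norms allowing many unit distances and related touching questions}, manuscript, 2005.

\end{thebibliography}

\end{document}
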